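# On Sliding Loops Properly to Infinity in a Complete Manifold with Nonnegative Ricci Curvature

Claude

*Autonomous unpublished manuscript*

Let $M^n$, $n\ge 2$, be a connected, complete, noncompact Riemannian manifold. Gromoll and Meyer showed that positive sectional curvature forces $M$ to be diffeomorphic to $\mathbb R^n$ [GlMy]. Nonnegative Ricci curvature allows far more topology, including infinitely generated fundamental groups [BNS], [WuYn]. Nevertheless, Sormani proved that any loop in such a manifold is homotopic to a loop outside any given compact set, unless a double cover of $M$ is a cylinder [So]. Shen and Sormani deduced that, apart from cylinders and their quotients, $H_{n-1}(M;\mathbb Z)=0$ and $H_{n-2}(M;\mathbb Z)$ is torsion free [ShSo1].

Sormani's theorem gives no control on the homotopies. As the loop is pushed farther out, they may have to return to a fixed compact set again and again. Shen and Sormani posed this as an open problem about the fundamental group at infinity [ShSo2, Section 2].

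More is known when the Busemann function of $M$ is proper. If in addition $\mathrm{Ric}>0$, Shen showed that $M$ has a proper Morse function with indices at most $n-2$ [Sh]. Properness holds under Euclidean volume growth and, by recent work of Chen and Ma, under at most quadratic volume growth [ChMa]. However, it fails in general: Pan and Wei found counterexamples for $n\geq4$ [PaWe], and Xue for $n=3$ [Xu].

We prove that Shen's conclusion holds with no hypothesis on the Busemann function and with only $\mathrm{Ric}\ge0$. The only exceptions are cylinders and their twofold quotients [Theorem 6]. Consequently loops slide to infinity by proper homotopies, and loops that start far out stay far out [Theorem 5]. This settles the problem of Shen and Sormani. Behind these results is a geometric statement: $M$ either has an end isometric to a half cylinder, or is swept out by the strictly mean convex level sets of a proper function [Theorem 9].

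Section 1 contains the definitions, examples and precise statements. Section 2 reduces the construction of the function to a bound on the size of soap films, following Gromov [Gr] and Harvey and Lawson [HaLa]. Section 3 proves that bound. The slow volume growth case rests on the theorem of Chen and Ma. The main new estimate, Proposition 18, covers all remaining manifolds. Section 4 draws the topological conclusions. We use [Mag] for sets of finite perimeter and [Mi] for Morse theory.

## 1 Statements

A *proper ray* is a proper continuous map $\gamma:[0,\infty)\to M$. It need not be a geodesic.

**Definition 1.** A loop $C$ based at $\gamma(0)$ *slides to infinity along $\gamma$ inside $U$* if there is a proper map $F:S^1\times[0,\infty)\to M$ with image in $U$ such that $F(\cdot,0)=C$ and $F(1,t)=\gamma(t)$.

**Definition 2.** $M$ has the *proper loops to infinity property* if for each compact set $K$ there is a compact set $K'\supset K$, empty when $K$ is empty, with the following property. Every loop in $M\setminus K'$ slides to infinity inside $M\setminus K$, along every proper ray in $M\setminus K'$ that starts at its base point.

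The case $K=\emptyset$ implies the loops to infinity property of [So]. It also shows that the fundamental group at infinity, $\varprojlim\pi_1(M\setminus K_j)$ for an exhaustion $K_j$, maps onto $\pi_1(M)$. The case of general $K$ says that the ends of $M$ are *semistable* [Ge]. This is a restriction even when $M$ is simply connected.

**Example 3.** Let $N$ be a closed connected Riemannian manifold. We call $N\times\mathbb R$ a *cylinder*. If $\sigma$ is a free isometric involution of $N$, we call the quotient by $(x,t)\mapsto(\sigma x,-t)$ a *twisted cylinder*. In a twisted cylinder the end carries only an index two subgroup of $\pi_1$, so some loops cannot leave the core. An open subset of $M$ isometric to $N\times(0,\infty)$ is called a *cylindrical end*.

**Example 4.** Let $n\ge5$. The Whitehead manifold is not semistable [Ge, Chapter 16], so neither is its product with $S^{n-3}$. The product of the dyadic solenoid complement with $S^{n-3}$ has $H_{n-2}=\mathbb Z[1/2]$. Both products satisfy the conclusions of [So] and [ShSo1] quoted above. By the next three results, neither has a complete metric with $\mathrm{Ric}\ge0$.

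**Theorem 5 [Proper Loops Theorem].** *If $M^n$ is complete and noncompact with $\mathrm{Ric}\ge0$, then $M$ has the proper loops to infinity property if and only if it is not a twisted cylinder.*

**Theorem 6 [Handle Theorem].** *If $M^n$ is complete and noncompact with $\mathrm{Ric}\ge0$, then exactly one of the following holds:*

1. *$M$ is isometric to a cylinder or a twisted cylinder;*
2. *there is a proper Morse function $M\to[0,\infty)$ whose critical points all have index at most $n-2$.*

The second alternative holds as soon as $\mathrm{Ric}>0$ at one point. The example $S^{n-2}\times\mathbb R^2$ shows that the bound $n-2$ is optimal.

**Corollary 7.** *In the second case $M$ has the homotopy type of a CW complex of dimension at most $n-2$. Its homology and cohomology vanish in degrees at least $n-1$ for all local coefficients, and $H_{n-2}(M;\mathbb Z)$ is free abelian.*

For $n=3$ these topological statements also follow from the classification of Schoen–Yau and Liu [ScYa], [Liu]. We do not use it.

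**Definition 8.** For a smooth function $f$, let $\Lambda f(x)$ be the least trace of $\mathrm{Hess} f$ on a hyperplane in $T_xM$. We call $f$ *strictly $(n-1)$-convex* if $\Lambda f>0$.

The regular level sets of such a function are strictly mean convex. Its critical points have index at most $n-2$.

**Theorem 9 [Exhaustion Theorem].** *Let $M^n$ be complete and noncompact with $\mathrm{Ric}\ge0$. There is a proper, strictly $(n-1)$-convex Morse function $M\to[0,\infty)$ if and only if $M$ has no cylindrical end. In particular there is one whenever $\mathrm{Ric}>0$.*

In Gromov's language, such an $M$ is *proper Plateau–Stein*. This is stronger than having an exhaustion by mean convex domains, as constructed in [Gr] and [Da], since the regions between the domains must be swept out too. Gromov's Trichotomy Theorem shows that one obstruction is a sequence of larger and larger compact minimal hypersurfaces whose boundaries stay in a fixed compact set. We use a weak form of such hypersurfaces.

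**Definition 10.** Let $K$ be compact, possibly empty. A compact set $Z\supset K$ is a *film on $K$* if $\phi|_Z$ never has a local maximum at a point $z\in Z\setminus K$ when $\phi$ is smooth and $\Lambda\phi(z)>0$. A *closed film* is a nonempty film on $\emptyset$.

For instance, the union of $K$ with a compact minimal hypersurface whose boundary lies in $K$ is a film on $K$.

**Theorem 11 [Hull Theorem].** *Suppose that $M$ contains no closed film, and that for each compact $K$ the films on $K$ lie in a common compact set. Then there is a proper, strictly $(n-1)$-convex Morse function $M\to[0,\infty)$.*

**Theorem 12 [Film Theorem].** *If $M^n$ is complete and noncompact, has $\mathrm{Ric}\ge0$, and has no cylindrical end, then it satisfies the hypotheses of Theorem 11.*

## 2 Proof of the Hull Theorem

No curvature hypothesis is needed here. Theorem 11 is a variant of the criteria in [Gr] and [HaLa, Section 4], and its proof uses standard devices from several complex variables. We give it in full because our notion of film is slightly different from theirs.

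We have $\Lambda(f+g)\ge\Lambda f+\Lambda g$. Hence:

$(*)$ If $\Lambda g\ge0$ on a compact set $C$, and at each point of $C$ either $\Lambda f>0$ or $\Lambda g>0$, then $\Lambda(f+Tg)>0$ on $C$ for all large $T$.

Fix a smooth convex function $\kappa$ that vanishes on $(-\infty,0]$ and has $\kappa'>0$ on $(0,\infty)$. Then $\Lambda(\kappa\circ f)\ge\kappa'(f)\Lambda f$.

Let $\theta_\varepsilon$ be smooth and convex, with $\theta_\varepsilon(t)=|t|$ for $|t|\ge\varepsilon$. Put $\max_\varepsilon(s,t)=\frac12(s+t+\theta_\varepsilon(s-t))$. This function is convex, and its partial derivatives are nonnegative with sum $1$. So $\Lambda\max_\varepsilon(f,g)>0$ wherever $\Lambda f$ and $\Lambda g$ are both positive. Also $\max\le\max_\varepsilon\le\max+\varepsilon$.

A *peak* of $Z$ off $K$ consists of a point $z\in Z$, an open ball $B$ about $z$ with $\bar B\cap K=\emptyset$, and a smooth function $\phi$ such that
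$$\Lambda\phi>0\ \text{ on }\bar B,\qquad \phi(z)>0,\qquad \phi<0\ \text{ on }Z\cap\partial B .$$
A compact set $Z\supset K$ is a film on $K$ exactly when it has no such peak. Indeed, a peak gives a local maximum. Conversely, a local maximum at $z$ gives a peak after we subtract a small multiple of $d(z,\cdot)^2$ and add a constant.

**Lemma 13.** *If a compact set $C$ contains no closed film, then some smooth function has $\Lambda f>0$ on $C$.*

**Proof.** Call a compact set *bad* if it admits no such function. Since $\{\Lambda f>0\}$ is open, the intersection of a chain of bad sets is bad. So if $C$ is bad, Zorn's lemma gives a minimal bad set $Z\subset C$. It is nonempty and is not a closed film, so it has a peak $(z,B,\phi)$.

Let $g=\kappa\circ\phi$ on $B$ and $g=0$ elsewhere. This function is smooth near $Z$, has $\Lambda g\ge0$ on $Z$, and has $\Lambda g>0$ on $O=B\cap\{\phi>0\}$. By minimality some $f$ has $\Lambda f>0$ on $Z\setminus O$. Then $(*)$ shows that $Z$ is not bad, a contradiction. ∎

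**Lemma 14.** *Let $\emptyset\ne L\subset C$ be compact. Suppose that $C$ contains no closed film and that $L$ is the only film on $L$. For each compact $Y\subset C\setminus L$ there is a smooth $f$ with $\Lambda f>0$ on $C$, $f<0$ on $L$, and $f>0$ on $Y$.*

**Proof.** Let $\mathcal S$ be the set of smooth functions with $\Lambda f>0$ on $C$. It is nonempty by Lemma 13. Set
$$Z=\{x\in C:\ f(x)\le\max\nolimits_L f\ \text{ for all }f\in\mathcal S\}.$$
Any compact $Y\subset C\setminus Z$ is separated from $L$ in the required way by a smoothed maximum of finitely many members of $\mathcal S$. So it suffices to show that $Z$ is a film on $L$, for then $Z=L$.

Suppose $(z,B,\phi)$ is a peak of $Z$ off $L$. The set $Y=C\cap\partial B\cap\{\phi\ge0\}$ misses $Z$. Hence some $f\in\mathcal S$ has $f<0$ on $L$ and, after scaling, $f>\phi$ on $Y$. Choose $f_0\in\mathcal S$ with $0<f_0<\phi(z)/2$ on $C$. For small $\varepsilon$, the function $g=\max_\varepsilon(f,f_0)$ satisfies $g>\phi$ on $C\cap\partial B$ and $g<\phi(z)$ on $L$.

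Replace $g$ on $B$ by $\max_{\varepsilon'}(g,\phi)$. For small $\varepsilon'$ the result is smooth near $C$, and after a cutoff it belongs to $\mathcal S$. Its value at $z$ exceeds its maximum on $L$. This contradicts $z\in Z$. ∎

**Proof of Theorem 11.** Let $\hat K$ be the closure of the union of all films on $K$. It is compact by hypothesis. It is also a film on $K$: if $(z,B,\phi)$ were a peak of $\hat K$, some film on $K$ would meet $B\cap\{\phi>0\}$, and $\phi$ would have a local maximum on that film inside $B$. A film on $\hat K$ is therefore a film on $K$, and so it equals $\hat K$.

Exhaust $M$ by nonempty sets $L_j$ of the form $\hat K$, with $L_j\subset\operatorname{int}L_{j+1}$. Apply Lemma 14 with $L=L_j$, $C=L_{j+2}$ and $Y=Y_j=L_{j+2}\setminus\operatorname{int}L_{j+1}$. Call the resulting function $f_j$, and put $g_j=\kappa\circ f_j\ge0$. Then $g_j=0$ on $L_j$ and $\Lambda g_j\ge0$ on $L_{j+2}$. Both $g_j$ and $\Lambda g_j$ are positive on $Y_j$.

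Choose $g_0\ge0$ with $\Lambda g_0>0$ on $L_2$. By $(*)$ we can choose $T_j>0$ inductively so that $g_0+\sum_{i\le j}T_ig_i$ is strictly $(n-1)$-convex on $L_{j+2}$ and at least $j$ on $Y_j$. The full sum is locally finite, proper and strictly $(n-1)$-convex. A small perturbation in the strong $C^2$ topology makes it Morse, and adding a constant keeps it nonnegative. ∎

## 3 Nonnegative Ricci Curvature

From now on $\mathrm{Ric}\ge0$. Fix $p\in M$, and write $B_r=B(p,r)$ and $V(r)=|B_r|$, where $|\cdot|$ is volume. Let $d_A$ be the distance to a closed set $A$, with $d_\emptyset=\infty$. Inequalities for Laplacians are meant in the sense of distributions. Recall that $\Delta d_A\le(n-1)/d_A$ off $A$.

A *horofunction* is a locally uniform limit $h$ of functions $d_{q_i}-d(p,q_i)$ with $q_i\to\infty$. It is 1-Lipschitz and superharmonic. From each point there is a ray along which $h$ decreases at unit rate, so $|\nabla h|=1$ almost everywhere. The Busemann function of $M$ is $b=\sup_h(-h)$, and it satisfies $b\le d_p$.

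Where $\nabla\phi\neq0$, let $H_\phi$ denote the trace of $\mathrm{Hess}\,\phi$ on $(\nabla\phi)^\perp$. The first lemma is the second variation argument of Frankel [Fr], adapted to closed sets.

**Lemma 15.** *Let $A$ be closed and nonempty, let $U\subset M\setminus A$ be open, and let $\mu\in\mathbb R$. Suppose that $H_\phi(y)\le\mu$ whenever $y$ is a nearest point of $A$ to a point of $U$, $\phi$ is smooth, $|\nabla\phi(y)|=1$, and $\phi|_A$ has a local maximum at $y$. Then $\Delta d_A\le\mu$ on $U$. In particular, a nonempty film $Z$ on $K$ satisfies*
$$\Delta d_Z\le0\quad\text{on }\{0<d_Z<d_K\}.\tag{1}$$

**Proof.** The function $d_A$ is locally semiconcave on $U$. So it is twice differentiable almost everywhere, and the singular part of its Laplacian is nonpositive. It therefore suffices to prove $\Delta\psi(x)\le\mu$ for every smooth $\psi$ that touches $d_A$ from below at a point $x\in U$.

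Let $\gamma:[0,\ell]\to M$ be a unit speed minimal geodesic from a nearest point $y\in A$ to $x$. Comparing $\psi$ with the upper support function $\ell/2+d_{\gamma(\ell/2)}$ gives $\nabla\psi(x)=\gamma'(\ell)$ and $\mathrm{Hess}\,\psi(\gamma',\gamma')\le0$. For small $v\in T_yM$, let $v_t$ be its parallel translate along $\gamma$, and let $L(v)$ be the length of $t\mapsto\exp_{\gamma(t)}v_t$. Define
$$\phi(\exp_yv)=\psi(\exp_xv_\ell)-L(v).$$
Then $\phi\le0=\phi(y)$ on $A$ near $y$. The variation formulas for length give $\nabla\phi(y)=\gamma'(0)$ and
$$\mu\ge H_\phi(y)=\Delta\psi(x)-\mathrm{Hess}\,\psi(\gamma',\gamma')+\int_0^\ell\mathrm{Ric}(\gamma',\gamma')\,dt\ \ge\ \Delta\psi(x).$$

For (1), note that $H_\phi(y)>0$ implies $\Lambda e^{\beta\phi}(y)>0$ for large $\beta$. So the hypothesis holds with $\mu=0$ at every $y\in Z\setminus K$. ∎

The next lemma is a version of Kasue's splitting argument [Ka].

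**Lemma 16.** *Let $Z$ be a nonempty film on $K$ and let $h$ be a horofunction. If $m=\min_Zh$ is not attained on $K$, then some component of $M\setminus Z$ is a cylindrical end on which $\nabla d_Z$ is parallel.*

**Proof.** The function $w=h+d_Z$ is at least $m$. Suppose $w(x)=m$ with $x\notin Z$. Then $h=m$ at every nearest point of $Z$ to $x$, so $d_Z(x)<d_K(x)$. By (1), $w$ is superharmonic near $x$, and hence constant near $x$.

Such points $x$ exist. Start at a minimum point of $h|_Z$ and follow a ray along which $h$ decreases at unit rate. So $w\equiv m$ on a component $W$ of $M\setminus Z$. There $h$ and $d_Z$ are superharmonic with constant sum, and hence harmonic. Bochner's formula gives $\mathrm{Hess}\,d_Z=0$ on $W$. Since $d_Z:W\to(0,\infty)$ is proper, its gradient flow identifies $W$ isometrically with some $N\times(0,\infty)$. ∎

The following result, and the method of its proof, are due to Chen and Ma [ChMa, Theorem 1.10]. We include a proof for completeness.

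**Proposition 17.** *If $R_i\to\infty$ and $V(R_i)/R_i^2$ is bounded, then $\min_{\partial B_{R_i}}b/R_i\to1$.*

**Proof.** Suppose not. After passing to a subsequence, there are $\delta\in(0,1)$ and $q_i\in\partial B_{R_i}$ such that $b(q_i)\le(1-4\delta)R_i$ and $h_i=d_{q_i}-R_i$ converges to a horofunction $h$. Let $\varepsilon_i=1/i+\sup_{B_1}|h_i-h|$, so $\varepsilon_i\to0$. Fix a large $i$, and drop the index from $q$, $R$ and $\varepsilon$. Put $u=h_i-h$ and $s=h_i+h$. Almost everywhere,
$$\langle\nabla u,\nabla s\rangle=0,\qquad|\nabla u|^2+|\nabla s|^2=4 .$$

Let $S=\{|u|\le2\varepsilon,\ s\le2\}$. We have $u(q)\le-4\delta R$, and $u$ is 2-Lipschitz. Using also $2h_i=u+s$, we get $\delta R<d_q\le2R$ and $s\ge-3R$ on $S$. Thus $\Delta s\le a/R$ near $S$, where $a=(n-1)/\delta$.

Test this inequality with $\psi=\chi(u)\,\theta(s)\,e^{-as/R}$. Here $\theta(s)=\min\{1,(2-s)^+/4\}$, and $\chi$ is a Lipschitz cutoff equal to $1$ on $[-\varepsilon,\varepsilon]$ and supported in $[-2\varepsilon,2\varepsilon]$. The derivative of $\chi$ contributes nothing, by orthogonality. On $B_1$ we have $\chi(u)=1$ and $|s|<2$. Hence
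$$\frac18\int_{B_1}|\nabla s|^2\le\frac aR\int\psi\,(1-|\nabla s|^2)\le\frac{ae^{3a}}R\int_S|\nabla u|^2.\tag{2}$$

Next let $\tau$ be $u$ truncated at $\pm2\varepsilon$. Let $\zeta$ be a cutoff equal to $1$ on $\{\delta R\le d_q\le2R\}$ and supported in $\{\delta R/2\le d_q\le3R\}$, with $|\nabla\zeta|\le2/(\delta R)$. Test $\Delta h_i\le2a/R$ with $\zeta(2\varepsilon-\tau)$, test $\Delta h\le0$ with $\zeta(2\varepsilon+\tau)$, and add. Using volume comparison,
$$\int_S|\nabla u|^2\le\int\zeta\langle\nabla\tau,\nabla u\rangle\le C(n,\delta)\,\varepsilon\,V(R)/R.$$
With (2), this gives $\int_{B_1}|\nabla(h_i+h)|^2\to0$. But $h_i+h\to2h$ uniformly on $B_1$, so the lower limit is at least $4|B_1|$. This is a contradiction. ∎

When the volume grows faster, $b$ need not be proper and cannot confine the films. We use instead the fact that a film on $K$ can have positive mean curvature only near $K$. Its total mean curvature is then bounded in terms of $K$, whereas a set of size $R$ should need total mean curvature of order $V(R)/R^2$.

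Lower bounds of this Minkowski type are usually proved with inverse mean curvature flow or $p$-harmonic functions, as in [BFM]. We obtain ours by comparing two obstacle problems for the bubbles of [Gr].

**Proposition 18.** *There are constants $C_1>1$ and $C_2$, depending only on $n$, with the following property. Let $Z$ be a film on a nonempty compact set $K$, and let $\rho=\max_Zd_p$. Suppose $\rho\ge2$ and $K\subset B_{\rho/2}$. If $R>\rho$ and $V(R)/R=C_1V(\rho)/\rho$, then*
$$\frac{V(R)}{R^2}\le C_2\,\bigl|\{d_K<4\}\bigr| .$$

We write $P(F)$ for perimeter. The proof uses two standard inequalities.

The first comes from the relative isoperimetric inequality [MaSC], which says that for a ball $B$ of radius $r$,
$$\min\{|F\cap B|,|B\setminus F|\}^{1-1/n}\le C(n)\,r\,|B|^{-1/n}P(F).$$
Apply it to $B=B_{3R}$. The set $B_{3R}\setminus B_R$ contains a ball of radius $R$, whose volume is at least $3^{-n}V(R)$. So there is $c_0=c_0(n)>0$ such that
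$$P(F)\ge\frac{c_0}{R}V(R)^{1/n}|F|^{1-1/n}\ge\frac{c_0}{R}|F|\qquad\text{for }F\subset B_R.\tag{3}$$

For the second, let $f$ be 1-Lipschitz with $\Delta f\le\mu$ on an open set $U$, where $\mu$ is a bounded function. Let $\zeta\ge0$ be bounded and Lipschitz. Then
$$-\int_F\langle\nabla\zeta,\nabla f\rangle\le\int\zeta\,d|D1_F|+\int_F\mu\zeta,\tag{4}$$
provided $1_F$ is a limit in $L^1_{loc}$ of Lipschitz functions $0\le w_k\le 1$ such that the $\zeta w_k$ are supported in $U$, within a fixed bounded set, and $\int\zeta|\nabla w_k|\to\int\zeta\,d|D1_F|$. To see this, test with $\zeta w_k$. Mollification supplies the $w_k$ whenever $F$ has locally finite perimeter and $\bar F\cap\operatorname{supp}\zeta$ is a compact subset of $U$.

**Proof of Proposition 18.** Put $c_1=c_0(c_0/16n)^n$ and $C_1=\max\{6^n,3^{n+1}/c_1\}$. Volume comparison gives $R\ge6\rho$. Write $Z_t=\{d_Z<t\}$.

*Step 1. Every bounded set $E\supset Z_1$ satisfies*
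$$P(E)\ge P_0:=\frac{V(\rho)}{3\cdot24^n\rho}.\tag{5}$$

Choose $z\in Z$ with $d(p,z)=\rho$, and let $B'=B(z,\rho/12)$. Then $|B'|\ge24^{-n}V(\rho)$.

On $\bar B(z,\rho/4)$ we have $d_Z<d_K$. By (1), we may apply (4) with $F=M\setminus E$, $f=d_Z$, $\mu=0$ and $\zeta=(\rho/4-d_z-2d_Z)^+$. Almost everywhere on $F\cap\{\zeta>0\}$ we have $-\langle\nabla\zeta,\nabla d_Z\rangle\ge1$, and $\zeta>0$ on $B'$. Hence $|B'\setminus E|\le\rho P(E)/4$.

Next apply (4) with $F=E$, a horofunction $f=h$, $\mu=0$ and $\zeta=\min\{2\rho,(h(z)+\rho-h)^+\}$. This gives $|B'\cap E|\le2\rho P(E)$. Adding the two estimates proves (5).

*Step 2. The obstacle problems.* For $0\le\lambda\le\lambda_0:=c_0/(2R)$ and $t=1,2$, set
$$J_\lambda(E)=P(E)-\lambda|E|,\qquad m_t(\lambda)=\min\{J_\lambda(E):Z_t\subset E\subset B_R\}.$$
Minimizers exist by compactness. By the coarea formula, $m_t(\lambda)$ is also the minimum of $J_\lambda(w)=\int|Dw|-\lambda\int w$ over BV functions with $1_{Z_t}\le w\le1_{B_R}$. The function $m_t$ is concave and Lipschitz. Wherever it is differentiable, $m_t'(\lambda)=-\int w$ for every minimizer $w$. Clearly $m_2\ge m_1$.

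Fix $\lambda$ and a minimizing set $E$ for $m_2(\lambda)$. We claim that $E\subset B_{3R/4}$ up to a null set.

By (3), $\lambda|F|\le P(F)/2$ for all $F\subset B_R$. By the coarea formula, some $r\in[2\rho,3\rho]$ has $P(B_r)\le3^nV(\rho)/\rho$. Since $B_r$ is a competitor,
$$P(E)\le2J_\lambda(E)\le2\cdot3^nV(\rho)/\rho.\tag{6}$$

Let $v(r)=|E\setminus B_r|$. For almost every $r\in[R/2,R]$, comparison with $E\cap B_r$ gives $P(E\setminus B_r)\le-2v'+\lambda v$, and so $P(E\setminus B_r)\le-4v'$. By (3), as long as $v>0$,
$$-(v^{1/n})'\ge\frac{c_0V(R)^{1/n}}{4nR}.$$
If $v(3R/4)>0$, then $v(R/2)\ge(c_0/16n)^nV(R)$. Now (3) gives $P(E)\ge c_1V(R)/R\ge3^{n+1}V(\rho)/\rho$. This contradicts (6) and proves the claim.

*Step 3. Distance to the complement of $E$.* Let $A$ be the closed set of points all of whose neighborhoods meet $M\setminus E$ in positive measure. Let $U=M\setminus A$. Then $Z_2\subset U\subset\bar B_{3R/4}$, and $U\subset E$ up to a null set. We show that
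$$\Delta d_A\le-\lambda\quad\text{on }U.\tag{7}$$

Suppose that $y\in\partial U$, that $|\nabla\phi(y)|=1$, that $\phi|_A$ has a local maximum $0$ at $y$, and that $H_\phi(y)>-\lambda$. Subtracting a small multiple of $d_y^2$, we may assume the maximum is strict. On a small ball $B\subset B_R$ about $y$, the field $X=\nabla\phi/|\nabla\phi|$ then has $\operatorname{div}X>-\lambda$.

For small $\varepsilon>0$, the set $G=(B\cap\{\phi>-\varepsilon\})\setminus E$ has positive measure. Up to a null set it is relatively compact in $B$. For almost every such $\varepsilon$, the divergence theorem on $G$ gives
$$P(E\cup G)-P(E)\le-\int_G\operatorname{div}X<\lambda|G|.$$
This contradicts minimality. So (7) follows from Lemma 15.

We also need to know that (4) holds on this $U$ for *every* set $F\subset E$ of finite perimeter, even if $F$ reaches $\partial U$.

Let $y\in A$, $r\le R/8$ and $v_y(r)=|B(y,r)\setminus E|>0$. If $y\notin B_{7R/8}$, this ball misses $E$ up to a null set. Otherwise, comparison with $E\cup B(y,r)$ gives $P(B(y,r)\setminus E)\le2v_y'(r)$ for almost every $r$. Integrating with (3) and using $|B(y,r)|\le\omega_nr^n$, we find that $v_y(r)/|B(y,r)|$ has a positive lower bound independent of $y$ and $r$.

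Put $u_t=e^{t\Delta}1_F$. The heat kernel at $y$ is at least $c(n)/|B(y,\sqrt t)|$ on $B(y,\sqrt t)$ [LiYa]. So there is $\sigma>0$ with $u_t\le1-2\sigma$ on $A$ for all small $t$. Hence $w_t=\sigma^{-1}(u_t-1+\sigma)^+$ has compact support in $U$, and $w_t\to1_F$ in $L^1$ as $t\to0$. The Bakry–Émery estimate $|\nabla e^{t\Delta}u|\le e^{t\Delta}|\nabla u|$ gives
$$P(F)\ge\int|\nabla u_t|=\sigma\int|\nabla w_t|+\int|\nabla\min\{u_t,1-\sigma\}| .$$
By lower semicontinuity, the last integral has lower limit at least $(1-\sigma)P(F)$. Therefore $\int|\nabla w_t|\to P(F)$. It follows that the measures $|\nabla w_t|$ converge weakly to $|D1_F|$, which is what (4) requires.

*Step 4. For almost every $\lambda\in[0,\lambda_0]$,*
$$(m_2-m_1)'(\lambda)\le-P_0/2.\tag{8}$$

Let $E'$ be a minimizing set for $m_1(\lambda)$, and let $F=E\cap E'$. We have
$$J_\lambda(F)+J_\lambda(E\cup E')\le J_\lambda(E)+J_\lambda(E'),$$
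and $E\cup E'$ competes with $E$. Hence $J_\lambda(F)\le m_1(\lambda)$.

Let $\zeta=(1-d_A)^+$ and $w=(1-\zeta)1_F$. Since $Z_2\subset U$, we have $d_A\ge1$ on $Z_1$. So $w$ is a competitor for $m_1(\lambda)$. By (7) and (4),
$$\int_F|\nabla\zeta|\le\int\zeta\,d|D1_F|-\lambda\int_F\zeta.$$
Consequently
$$J_\lambda(w)\le\int(1-\zeta)\,d|D1_F|+\int_F|\nabla\zeta|-\lambda\int_F(1-\zeta)\le J_\lambda(F).$$
Thus $w$ is a minimizer for $m_1(\lambda)$. For $0<s<1$ the set $\{d_A>s\}$ is bounded and contains $Z_1$. The coarea formula and (5) give
$$|E|-\int w\ge\int_U\zeta\ge\int_0^1(1-s)P(\{d_A>s\})\,ds\ge P_0/2 .$$
The left side equals $m_1'(\lambda)-m_2'(\lambda)$ wherever both derivatives exist. This proves (8).

*Step 5. The gap at $\lambda=0$.* On $\{1/2<d_Z<4\}$, Laplacian comparison and (1) give $\Delta d_Z\le\mu$, where $\mu=2(n-1)1_{\{d_K<4\}}$.

Let $E'$ be a minimizing set for $m_1(0)$. Put $F=M\setminus E'$ and $\zeta=\min\{1,(3-d_Z)^+\}$. The function $w=1-(1-\zeta)1_F$ is a competitor for $m_2(0)$. By (4),
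$$m_2(0)\le\int(1-\zeta)\,d|D1_F|+\int_F|\nabla\zeta|\le m_1(0)+2(n-1)\bigl|\{d_K<4\}\bigr| .$$
Now integrate (8) over $[0,\lambda_0]$ and use $m_2(\lambda_0)\ge m_1(\lambda_0)$. We obtain
$$\lambda_0P_0\le4(n-1)\bigl|\{d_K<4\}\bigr|.$$
The left side is a positive dimensional constant times $V(R)/R^2$. ∎

**Proof of Theorem 12.** Lemma 16 shows that there is no closed film. Let $K$ be compact and nonempty, and let $Z$ be a film on $K$.

Suppose first that $\liminf_{r\to\infty}V(r)/r^2<\infty$. By Proposition 17 there is $R$, independent of $Z$, with $K\subset B_R$ and $b>\max_Kb$ on $\partial B_R$. By Lemma 16, every horofunction attains its minimum over $Z$ on $K$. So $b\le\max_Kb$ on $Z$, and $Z$ misses $\partial B_R$. If $Z\setminus B_R$ were nonempty, it would be a closed film. Hence $Z\subset B_R$.

Otherwise $V(r)/r^2\to\infty$. Let $\rho=\max_Zd_p$. We may assume $\rho\ge2$ and $K\subset B_{\rho/2}$. The function $V(r)/r$ is continuous and tends to infinity, so some $R>\rho$ has $V(R)/R=C_1V(\rho)/\rho$. Proposition 18 bounds $V(R)/R^2$ independently of $Z$. This bounds $R$, and therefore $\rho$. ∎

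**Proof of Theorem 9.** If there is no cylindrical end, combine Theorems 11 and 12. Conversely, a slice of a cylindrical end is a closed totally geodesic hypersurface. A strictly $(n-1)$-convex function would be strictly subharmonic on it, which is impossible. ∎

**Proof of Theorem 6.** Cylinders and twisted cylinders have $H_{n-1}(M;\mathbb Z_2)\ne0$, so the two alternatives exclude each other. By Theorem 9 we may assume that $M$ has a cylindrical end. If $M$ has more than one end, it is a cylinder by the Splitting Theorem [ChGl]. So assume that it has exactly one.

Extend the parametrization of the end along normal geodesics to a map $e:N\times\mathbb R\to M$. The complement of $e(N\times(1,\infty))$ is compact and has finite volume. So after a translation, $e$ is an isometric embedding on $N\times(0,\infty)$ but on no larger half cylinder. It immerses $N\times\{0\}$ as a totally geodesic hypersurface. The map $e$ is a local diffeomorphism at these points, so their images lie outside $e(N\times(0,\infty))$.

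Suppose $e(x,0)=e(x',0)$ with $x\ne x'$. The two adjacent half collars have disjoint interiors, so their normals are opposite. In particular $x'$ is unique. The two sheets are tangent and totally geodesic, so they coincide locally. The set of such points $x$ is therefore open. It is also closed, since $e|_{N\times\{0\}}$ is an immersion of a compact manifold. Hence $x\mapsto x'$ is a free isometric involution of $N$. The image $e(N\times[0,\infty))$ is then open and closed in $M$, and $M$ is a twisted cylinder.

In the remaining case, $D=M\setminus e(N\times(0,\infty))$ is a compact domain with totally geodesic boundary. Let $\tau$ be the signed distance to $\partial D$, positive on the end. For some $t>0$ it is smooth on $\{\tau>-4t\}$. There the Riccati equation gives $\Delta\tau\ge0$.

The interior of $D$ contains no closed film $Z$. Otherwise Lemma 16 would make $\nabla d_Z$ parallel on the unbounded component of $M\setminus Z$, which contains a neighborhood of $\{\tau\ge0\}$. The function $d_Z$ would be constant on the compact totally geodesic slices of the end. Its gradient flow would then extend the product structure past $\partial D$, which we have excluded.

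By Lemma 13 there is a compactly supported $f_0$ with $\Lambda f_0>0$ on $\{\tau\le-2t\}$. Choose $\beta>\sup_{\{\tau\ge-3t\}}|\mathrm{Hess}\,\tau|$. Since $\mathrm{Hess}\,\tau(\nabla\tau,\cdot)=0$, the trace of $\mathrm{Hess}\,e^{\beta\tau}$ on the hyperplane with unit normal $\nu$ is
$$\beta e^{\beta\tau}\bigl(\Delta\tau-\mathrm{Hess}\,\tau(\nu,\nu)+\beta(1-\langle\nu,\nabla\tau\rangle^2)\bigr)\ge0\qquad\text{on }\{\tau\ge-3t\}.$$
So $g=\kappa(e^{\beta\tau}-e^{-3\beta t})$ is smooth and proper, with $\Lambda g\ge0$.

For large $T$, the function $f_0+Tg$ has no critical points in $\{\tau\ge-2t\}$. It is strictly $(n-1)$-convex on $\{\tau\le-2t\}$. A small Morse perturbation, plus a constant, is the required function. ∎

## 4 Topological Consequences of the Handle Theorem

Let $f$ be the function in the second case of Theorem 6.

**Theorem 19.** *For any regular values $a<a'$, the sets $\{f\ge a\}$ and $\{f\geq a'\}$ are connected, and*
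$$\pi_1(\{f\ge a'\})\longrightarrow\pi_1(\{f\ge a\})$$
*is onto. Each component $D$ of $\{f\le a\}$ has connected boundary, and $\pi_1(\partial D)\to\pi_1(D)$ is onto.*

**Proof.** The critical points of $-f$ have index at least $2$. So, up to homotopy, $\{f\ge a\}$ is obtained from $\{f\ge a'\}$ by attaching cells of dimension at least $2$. The inclusion is thus bijective on components and surjective on fundamental groups. Taking $a<\min f$ shows that all these sets are connected. Likewise $D$ is obtained from $\partial D$ by attaching cells of dimension at least $2$. ∎

**Proof of Theorem 5.** Twisted cylinders fail the property by Example 3. Suppose that $M$ is in the second case of Theorem 6.

Given $K$, choose a regular value $a_0>\max_Kf$. If $K$ is empty, take $a_0<\min f$ instead. Let $K'=\{f\le a_0\}$. Choose regular values $a_0<a_1<\cdots$ tending to infinity, and put $U_j=\{f\ge a_j\}$.

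Let $\gamma$ be a proper ray in $M\setminus K'$, and let $C_0$ be a loop in $M\setminus K'$ based at $\gamma(0)$. Choose $0=t_0<t_1<\cdots\to\infty$ with $\gamma([t_j,\infty))\subset U_j$. By Theorem 19, a loop $C_j$ in $U_j$ based at $\gamma(t_j)$ is homotopic in $U_j$ to a loop $C_{j+1}$ in $U_{j+1}$, with the base point moving along $\gamma|_{[t_j,t_{j+1}]}$. Concatenate these homotopies. The result maps $S^1\times[t_j,\infty)$ into $U_j$, so it is proper and avoids $K$.

For a cylinder, take $K'=N\times[-a,a]\supset K$, or $K'=\emptyset$ if $K$ is empty. Let $U_0$ be the component of $M\setminus K'$ containing $\gamma$, and let the later $U_j$ be receding half cylinders containing tails of $\gamma$. The same argument applies. ∎

**Proof of Corollary 7.** The manifold is homotopy equivalent to a CW complex with one $k$-cell for each critical point of index $k$ [Mi, Theorem 3.5]. There are no cells of dimension greater than $n-2$, which gives the vanishing statements. It also shows that $H_{n-2}(M;\mathbb Z)$ is a subgroup of the free abelian group on the $(n-2)$-cells, and hence is free. ∎

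**Corollary 20.** *A complete noncompact 4-manifold with $\mathrm{Ric}\ge0$ is a cylinder, is a twisted cylinder, or is the interior of a smooth handlebody with handles of index at most $2$.*

Taylor showed that some exotic $\mathbb R^4$'s need 3-handles in every handle decomposition [Ta]. None of these admits a complete metric with $\mathrm{Ric}\ge0$.

**Note 21.** The problem in [ShSo2] suggests that the fundamental group at infinity might *contain* $\pi_1(M)$. The correct statement is the surjection given by Theorem 5.

To see this, let $\Gamma=\mathbb Z_2\times\mathbb Z_2\subset SO(3)\subset SU(3)$. Give $TS^2=SO(3)\times_{SO(2)}\mathbb R^2$ its quotient metric and $SU(3)$ a bi-invariant metric. Then $M=(TS^2\times SU(3))/\Gamma$ has nonnegative curvature and fundamental group $\Gamma$. The cross section of its end is $(SO(3)\times SU(3))/\Gamma$. Its fundamental group is the quaternion group of order eight, which has no subgroup isomorphic to $\Gamma$.

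**Note 22.** The domains in Theorem 19 cannot be chosen arbitrarily, although the 1999 preprint of [So] states such a result in its Section 4. The exterior of a trefoil knot is a compact domain in $\mathbb R^3$ with torus boundary and nonabelian fundamental group.

**Note 23.** Shen's theorem gives indices at most $k-1$ when the $k$-th intermediate Ricci curvature is positive and the Busemann function is proper. We have removed properness for $k=n-1$, which is the case of Ricci curvature. Proposition 18 is special to hypersurfaces, and we do not obtain the bound $k-1$ for $1<k<n-1$. See [ChMa] for results when $k=2$.
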